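\documentclass[a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\om}{\omega}
\newcommand{\eps}{\varepsilon}
\newcommand{\ii}{\mathrm{i}}
\DeclareMathOperator{\Pf}{Pf}
\DeclareMathOperator*{\Res}{Res}

\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}
\parskip \smallskipamount

\begin{document}

\title{A Pfaffian That Counts Alternating Sign Matrices with a Frozen Rectangle,
and Tracy--Widom Fluctuations Along the Arctic Curve}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Andrews's binomial determinant counts cyclically symmetric rhombus tilings of
a holey hexagon, and it also counts alternating sign matrices. For the latter,
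far fewer exact formulas are known once a piece of the domain is removed. We
find a Pfaffian formula for the number of alternating sign matrices whose
upper left $r\times s$ block vanishes, for arbitrary $r$ and~$s$. Its entries
involve only binomial coefficients and the known boundary enumerations. From
it we deduce that the frozen boundary of a uniformly random alternating sign
matrix has fluctuations of order $n^{1/3}$, with the GUE Tracy--Widom law, at
every point of the arctic curve other than its four points of contact with the
border. The earlier one-point result, which rests on the recently proved
Colomo--Pronko conjecture, concerns square blocks and hence only the points on
the diagonals.
\end{abstract}

\section{Introduction}\label{sec.intro}

Much of the modern theory of plane partitions grew out of one determinant. In
1979 Andrews~\cite{Andrews} evaluated
\begin{equation}\label{eq.andrews}
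  \det_{0\leq i,j<n-1}\left(\delta_{i,j}+\binom{\lambda+i+j}{j}\right)
\end{equation}
for all $\lambda$. For $\lambda=2$ it counts descending plane partitions, and
its value is
\[
  A_n=\prod_{j=0}^{n-1}\frac{(3j+1)!}{(n+j)!}.
\]
Mills, Robbins and Rumsey~\cite{MRR} soon met the same numbers elsewhere. An
\emph{alternating sign matrix} (ASM) of order~$n$ is an $n\times n$ matrix over
$\{0,1,-1\}$ in which the nonzero entries of each row and column alternate in
sign and add up to~$1$. That there are $A_n$ of them was proved by
Zeilberger~\cite{Z1}, and again by Kuperberg~\cite{Kuperberg}.

The two families behave very differently when one changes the domain.
Descending plane partitions are cyclically symmetric rhombus tilings of a
hexagon with a triangular hole~\cite{Kratt}, and further holes lead to further
determinants. Koutschan and Thanatipanonda~\cite{KT} shifted the corner
of~\eqref{eq.andrews}, expanded the result into a sum of minors, and obtained
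closed forms for hexagons with four holes; their conjectures were settled
in~\cite{DKTW}. For rhombus tilings of a hexagon one also knows that the
boundary of the frozen region has Tracy--Widom fluctuations~\cite{BKMM}. ASMs,
in contrast, correspond to lattice paths that may touch, so the
Lindstr\"om--Gessel--Viennot lemma does not count them. The subject of this
paper is the effect of cutting a rectangle out of the corner of an ASM.

\begin{defn}\label{def.P}
For $0\leq r,s\leq n$, let $P_n(r,s)$ be the probability that the upper left
$r\times s$ block of a uniformly random ASM of order~$n$ is zero. Let $X_r$ be
the largest $s$ for which this block is zero, so that
$P_n(r,s)=\operatorname{Prob}(X_r\geq s)$.
\end{defn}

The points $(r,X_r)$ trace the boundary of the frozen corner. Colomo and Pronko
expressed $P_n(r,s)$ as a multiple integral~\cite{CP08} and predicted~\cite{CP10}
that the rescaled boundary tends to the \emph{arctic curve}
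\begin{equation}\label{eq.arctic}
  \alpha(1-\alpha)+\beta(1-\beta)+\alpha\beta=\tfrac14,\qquad 0\leq\alpha,\beta\leq\tfrac12.
\end{equation}
Aggarwal~\cite{Aggarwal} proved this. The fluctuations around the curve have so
far been identified only near the diagonal. Ayyer, Chhita and
Johansson~\cite{ACJ} showed that the maximum of the top path, which is attained
there, follows the GOE Tracy--Widom law. For a square block, Colomo and
Pronko~\cite{CP24,CP25} conjectured a determinant for $P_n(s,s)$ and showed that
it tends to the GUE Tracy--Widom distribution. Fischer and Reibnegger~\cite{FR}
found another determinant for the square case, and Li~\cite{Li} proved the
conjecture in 2026.

We treat all rectangles, by an argument that is independent of these works. We
first write $P_n(r,s)$ as an alternating sum over sets of deleted rows and
columns (Section~\ref{sec.comb}). Two auxiliary evaluations
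(Section~\ref{sec.lemmas}) turn this sum into a Pfaffian, whose square is again
a determinant of the shape ``identity plus a matrix of binomial sums''
(Theorem~\ref{thm.pf} in Section~\ref{sec.closed}). In Section~\ref{sec.tw} we
use it to prove that $X_r$ has GUE Tracy--Widom fluctuations whenever
$r/n$ tends to a number in $(0,\frac12)$ (Theorem~\ref{thm.tw}). By symmetry,
this covers all four arcs of the arctic curve apart from their endpoints. Some
open questions are collected in Section~\ref{sec.gen}.

\paragraph{Notation.}
We write $[m]=\{1,\dots,m\}$ and
$\Delta(z_1,\dots,z_m)=\prod_{i<j}(z_j-z_i)$, and we put
\[
  \om=e^{2\pi\ii/3},\qquad \kappa=\om^2-\om,\qquad Q(x,y)=x^2+xy+y^2.
\]
Thus $\kappa^2=-3$. For $I\subseteq[n]$ we write $\bar I=[n]\setminus I$ and
$x_I=(x_i)_{i\in I}$. Empty determinants and Pfaffians equal~$1$.

\section{Combinatorial Background}\label{sec.comb}

We use the six-vertex weights, stated directly for matrices. Let
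\[
  a(x,y)=\frac{x-\om^2y}{1-\om^2},\qquad b(x,y)=\frac{x-\om y}{1-\om}.
\]
An entry in position $(i,j)$ has weight $1$ if it equals $1$, and weight
$x_iy_j$ if it equals $-1$. A zero has weight $b(x_i,y_j)$ if the entries to its
left and the entries above it have the same sum, and weight $a(x_i,y_j)$
otherwise. The weight of an ASM is the product of the weights of its entries.
Let $Z_n(x;y)$ be the total weight of all ASMs of order~$n$, with $Z_0=1$, and
let $Z_n^{r,s}(x;y)$ be the total weight of those with a zero $r\times s$ block.
All weights are~$1$ when all variables are~$1$.

Two known facts are needed. First, by the Yang--Baxter equation, the total
weight of two adjacent columns, with prescribed partial row sums on both sides,
is symmetric in their two variables~\cite{Kuperberg}. Hence $Z_n^{r,s}$ is
symmetric in $y_{s+1},\dots,y_n$. Second, Stroganov~\cite{Stroganov} and
Okada~\cite{Okada06} proved that
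\begin{equation}\label{eq.schur}
  Z_n(x;y)=3^{-\binom n2}S_n(x,y),\qquad
  S_n(z_1,\dots,z_{2n})=\frac{\det(z_i^m)_{i\in[2n],\,m\in\mathcal E_n}}{\Delta(z)},
\end{equation}
where $\mathcal E_n=\{0,1,3,4,\dots,3n-3,3n-2\}$, in increasing order. So $Z_n$
is symmetric in all $2n$ variables.

If $b(x_1,y_1)=0$, only matrices with a $1$ in the upper left corner contribute,
and if $a(x_1,y_n)=0$, the same holds for the upper right corner. With the
symmetry, this gives Korepin's recursions~\cite{Korepin}:
\begin{equation}\label{eq.rec}
  \frac{Z_n(x;y)}{Z_{n-1}(x\setminus x_i;\,y\setminus y_j)}=
  \begin{cases}
    \prod_{i'\neq i}a(x_{i'},y_j)\prod_{j'\neq j}a(x_i,y_{j'}), & \text{if } x_i=\om y_j,\\[1ex]
    \prod_{i'\neq i}b(x_{i'},y_j)\prod_{j'\neq j}b(x_i,y_{j'}), & \text{if } x_i=\om^2y_j.
  \end{cases}
\end{equation}
In terms of $S_n$ they read
\begin{equation}\label{eq.recS}
  S_{n+1}(z,\om t,\om^2t)=\Pi(t)\,S_n(z),\qquad \Pi(t)=\prod_{i=1}^{2n}(t-z_i).
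\end{equation}

The following expansion takes the place of the sum of minors in~\cite{KT}. We
abbreviate
\[
  f(x,x')=\frac{\om x'-\om^2x}{x-x'},\qquad\text{so that}\qquad
  f(x,x')f(x',x)=\frac{Q(x,x')}{(x-x')^2}.
\]

\begin{prop}\label{prop.ie}
For $0\leq r,s\leq n$ we have
\begin{equation}\label{eq.ie}
  Z_n^{r,s}(x;y)=\sum_{k\geq0}(-1)^k\sum_{\substack{I\subseteq[r],\ J\subseteq[s]\\ |I|=|J|=k}}
  Z_{n-k}(x_{\bar I};y_{\bar J})\,Z_k(\om^2x_I;\om y_J)\,W_{I,J},
\end{equation}
where
\begin{align*}
  W_{I,J}={}&\prod_{i\in I}\Biggl(\prod_{i'\in[r]\setminus I}f(x_i,x_{i'})
     \prod_{j'\in[s]\setminus J}b(x_i,y_{j'})\prod_{j'>s}a(x_i,y_{j'})\Biggr)\\
  &\times\prod_{j\in J}\Biggl(\prod_{j'\in[s]\setminus J}f(y_{j'},y_j)
     \prod_{i'\in[r]\setminus I}b(x_{i'},y_j)\prod_{i'>r}a(x_{i'},y_j)\Biggr).
\end{align*}
\end{prop}
\begin{proof}
We use induction on $r$, the case $r=0$ being trivial. Let $r\geq1$, and let the
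variables other than $x_1$ be generic. The left side is a polynomial in $x_1$ of
degree at most $n-1$. So is the right side: each term is $O(x_1^{n-1})$ at
infinity, and simple poles at $x_1=x_i$ are excluded by the symmetry of the sum
in $x_1,\dots,x_r$. It remains to compare the two sides at $n$ values of $x_1$.

First let $x_1=\om y_j$ with $j\leq s$; by symmetry we take $j=1$. The left side
vanishes, because the entry $(1,1)$ has weight $b(x_1,y_1)=0$. On the right, the
same factor kills the terms in which exactly one of $I,J$ contains~$1$. We pair
each term $(I,J)$ with $1\notin I$, $1\notin J$ with the term
$(I\cup\{1\},J\cup\{1\})$. At $x_1=\om y_1$ one has
\begin{align*}
  f(x_1,x)\,b(x,y_1)&=a(x,y_1), & f(x,x_1)\,b(x,y_1)&=-b(\om^2x,\om y_1),\\
  f(y,y_1)\,b(x_1,y)&=a(x_1,y), & f(y_1,y)\,b(x_1,y)&=-b(\om^2x_1,\om y).
\end{align*}
Apply the first case of~\eqref{eq.rec} to $Z_{n-k}$ in the first term of the
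pair, and the second case to $Z_{k+1}$ in the other. Apart from the signs
$(-1)^k$ and $(-1)^{k+1}$, both terms become
\[
  \prod_{i\in I}b(\om^2x_i,\om y_1)\prod_{j\in J}b(\om^2x_1,\om y_j)
  \prod_{i\in\bar I\setminus\{1\}}a(x_i,y_1)\prod_{j\in\bar J\setminus\{1\}}a(x_1,y_j)
\]
times the term $(I,J)$ of the system without row~$1$ and column~$1$. So they
cancel.

Next let $x_1=\om^2y_j$ with $j>s$; by symmetry we take $j=n$. The upper right
entry is forced to be~$1$. Hence the left side is
$\prod_{i>1}b(x_i,y_n)\prod_{j<n}b(x_1,y_j)$ times $Z_{n-1}^{r-1,s}$, in the
variables other than $x_1,y_n$. On the right, the terms with $1\in I$ vanish. In
the others we apply~\eqref{eq.rec} to $Z_{n-k}$ and use
$f(x_i,x_1)\,a(x_i,y_n)=b(x_i,y_n)$ for $i\in I$. This extracts the same
product, and leaves the right side of~\eqref{eq.ie} for $(n-1,r-1,s)$.
\end{proof}

\section{Related Determinants}\label{sec.lemmas}

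Each term of~\eqref{eq.ie} contains two determinants of the
form~\eqref{eq.schur}. We shall merge them by an identity of
Okada~\cite{Okada98}; see also~\cite{IOTZ}. For vectors $X,F,G$ of length $2k$,
let $V(X;F,G)$ be the determinant whose $i$-th row is
$(F_i,G_i,X_iF_i,X_iG_i,\dots,X_i^{k-1}F_i,X_i^{k-1}G_i)$. Then
\begin{equation}\label{eq.okada}
  \Pf_{1\leq i,j\leq2k}\left(\frac{(F_iG_j-G_iF_j)(F'_iG'_j-G'_iF'_j)}{X_j-X_i}\right)
  =\frac{V(X;F,G)\,V(X;F',G')}{\Delta(X)}.
\end{equation}

\begin{lem}\label{lem.pf}
For $z=(z_1,\dots,z_{2n})$ and $w=(w_1,\dots,w_{2k})$ we have
\[
  \frac{S_k(w)\,S_{n+k}(z,w)}{S_n(z)}=
  \frac{\Delta(w^3)}{\Delta(w)^2}\Pf_{1\leq i,j\leq2k}\bigl(L(w_i,w_j)\bigr),
  \qquad
  L(w,w')=\frac{w'-w}{Q(w,w')}\,\frac{S_{n+1}(z,w,w')}{S_n(z)}.
\]
\end{lem}
\begin{proof}
Let $z$ be generic. Subtracting suitable combinations of the monomials $t^m$,
$m\in\mathcal E_n$, from $t^{3n}$ and from $t^{3n+1}$, we get polynomials that
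vanish at all $z_i$. Write them as $\Pi(t)F(t)$ and $\Pi(t)G(t)$. In the
determinant for $S_{n+k}(z,w)$, unitriangular column operations replace the last
$2k$ monomials by $t^{3j}\Pi F$ and $t^{3j}\Pi G$, $0\leq j<k$. The matrix
becomes block triangular, and therefore
\begin{equation}\label{eq.FG}
  \frac{S_{n+k}(z,w)}{S_n(z)}=\frac{V\bigl(w^3;F(w),G(w)\bigr)}{\Delta(w)}.
\end{equation}
Also $S_k(w)=V(w^3;1,w)/\Delta(w)$. Now apply~\eqref{eq.okada}, and identify the
entries by the case $k=1$ of~\eqref{eq.FG}.
\end{proof}

When all $z_i$ equal~$1$, the function $L$ is a boundary enumeration. For an ASM
of order $n+1$, let $i$ and $j$ be the columns of the $1$'s in its first and
last row. Summing over all these matrices, we define
\[
  H(p,q)=\frac1{A_n}\sum p^{i-1}q^{n+1-j},\qquad
  \hat H(p,q)=\frac1{A_n}\sum p^{i-1}q^{j-1}.
\]
Reflection of the matrices gives $H(p,q)=(pq)^nH(1/p,1/q)$ and
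$\hat H(p,q)=p^nH(1/p,q)$. Put $a(w)=a(w,1)$, $b(w)=b(w,1)$ and
$p(w)=b(w)/a(w)$. Let the first and last row have the variables $w,w'$, and set
all other variables to~$1$. Then~\eqref{eq.schur} yields, with $p=p(w)$ and
$q=p(w')$,
\begin{equation}\label{eq.bridge}
  \frac{S_{n+1}(1^{2n},w,w')}{S_n(1^{2n})}=\bigl(3\,a(w)\,a(w')\bigr)^nH(p,q).
\end{equation}
In particular $H$ is symmetric. We also record that
\begin{equation}\label{eq.moebius}
  w'-w=\kappa\,a(w)a(w')(q-p),\qquad
  Q(w,w')=3\,a(w)^2a(w')^2(1-p+pq)(1-q+pq).
\end{equation}

By Zeilberger's refined ASM theorem~\cite{Z2}, the number of ASMs of order $n$
whose first row has its $1$ in column $k+1$ is $A_{n-1}$ times the coefficient
of $p^k$ in
\begin{equation}\label{eq.h}
  h_n(p)=\binom{2n-2}{n-1}^{\!-1}\sum_{k=0}^{n-1}\binom{n-1+k}{n-1}\binom{2n-2-k}{n-1}p^k
  ={}_2F_1(1-n,n;2-2n;p).
\end{equation}
Part~(a) of the next lemma is Stroganov's formula~\cite{Stroganov}; we include
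the short proof.

\begin{lem}\label{lem.H}
Let $F_n(p)=p\,h_n(p)$ and $G_n(p)=(1-p)\,h_{n+1}(p)$.
\begin{itemize}
\item[\rm(a)] We have
\begin{align*}
  (q-p)\,H(p,q)&=\frac{A_{n-1}}{A_n}\bigl(G_n(p)F_n(q)-F_n(p)G_n(q)\bigr),\\
  (1-pq)\,\hat H(p,q)&=\frac{A_{n-1}}{A_n}\bigl(G_n(p)F_n(q)+F_n(p)G_n(q)\bigr).
\end{align*}
\item[\rm(b)] If $1-p+pq=0$, then $H(p,q)=p^n$. If $p+q=1$, then
$\hat H(p,q)=1$. If $p+q-pq=0$, then $\hat H(p,q)=p^nq^n$.
\end{itemize}
\end{lem}
\begin{proof}
By the case $k=1$ of~\eqref{eq.FG}, together with \eqref{eq.bridge}
and~\eqref{eq.moebius}, the function $\Theta(p,q)=(q-p)H(p,q)$ satisfies the
three-term Pl\"ucker relation
\[
  \Theta(p,q)\,\Theta(0,1)=\Theta(p,1)\,\Theta(0,q)-\Theta(0,p)\,\Theta(q,1).
\]
The definition of $H$ gives $\Theta(0,1)=1$, $\Theta(p,1)=G_n(p)$ and
$\Theta(0,q)=F_n(q)A_{n-1}/A_n$. This is the first formula in~(a). The second
follows on replacing $p$ by $1/p$, since $h_n$ is palindromic.

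For~(b) take $w'=\om w$, so that $q=1-1/p$ and $a(w')=-\om^2b(w)$.
By~\eqref{eq.recS}, the left side of~\eqref{eq.bridge} is
$(\om^2w-1)^{2n}=(-3\om^2b(w)^2)^n$. Hence $H(p,q)=p^n$. The statements about
$\hat H$ follow from this one and the symmetry of~$H$.
\end{proof}

\section{Closed Form for $P_n(r,s)$}\label{sec.closed}

We now define the entries of the Pfaffian:
\begin{align}
  M(u,v)&=\frac{\hat H(u,v)}{1-u-v}+\frac{\hat H(u,v)-u^nv^n}{u+v-uv}
     =\sum_{i,j\geq0}M_{i,j}u^iv^j,\label{eq.M}\\
  K(u,v)&=\frac{H(u,v)-v^n}{1-v+uv}-\frac{H(u,v)-u^n}{1-u+uv}
     =\sum_{i,j\geq0}K_{i,j}u^iv^j.\label{eq.K}
\end{align}
By Lemma~\ref{lem.H}(b), the last three of these four fractions are polynomials.
Note that $K$ is antisymmetric. Finally, let $\gamma_{i,j}$ be the coefficient
of $u^{r-1-i}v^{s-1-j}$ in $(1-u)^s(1-v)^r/(1-u-v)$. We form two antisymmetric
matrices of order $r+s$, with $0\leq i,i'<r$ and $0\leq j,j'<s$:
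\[
  \mathbf A=\begin{pmatrix}-(K_{i,i'})&(M_{i,j})\\-(M_{i,j})^T&(K_{j,j'})\end{pmatrix},
  \qquad
  \mathbf C=\begin{pmatrix}0&(\gamma_{i,j})\\-(\gamma_{i,j})^T&0\end{pmatrix}.
\]

\begin{thm}\label{thm.pf}
For $1\leq r,s\leq n$ we have $P_n(r,s)=\sum_{k\geq0}(-1)^kT_k$, where $T_0=1$
and
\begin{multline}\label{eq.T}
  T_k=\frac{(-1)^{\binom k2}}{k!^2}\oint\!\cdots\!\oint
  \Pf\begin{pmatrix}-K(u_i,u_j)&M(u_i,v_j)\\-M(u_j,v_i)&K(v_i,v_j)\end{pmatrix}
  \det\left(\frac1{1-u_i-v_j}\right)\\
  \times\prod_{i=1}^k\frac{(1-u_i)^s}{u_i^r}\,\frac{(1-v_i)^r}{v_i^s}\,
  \frac{du_i\,dv_i}{(2\pi\ii)^2}.
\end{multline}
Here the blocks have order $k$, and the contours are positively oriented
circles around~$0$ with $|u_i|+|v_j|<1$. Equivalently,
\begin{equation}\label{eq.finite}
  P_n(r,s)=\sum_{|U|\text{ even}}(-1)^{|U|/2}\Pf\mathbf A_U\,\Pf\mathbf C_U
  =\sqrt{\det(\mathbf I+\mathbf A\mathbf C)},
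\end{equation}
where $\mathbf A_U$ and $\mathbf C_U$ are the principal submatrices with index
set~$U$.
\end{thm}
\begin{proof}
We divide~\eqref{eq.ie} by $Z_n$, rewrite each term as a Pfaffian times a Cauchy
determinant, and then let all variables tend to~$1$. Put $z=(x,y)$ and
\begin{align*}
  \phi(x)&=\prod_{i\leq r}f(x,x_i)\prod_{j\leq s}b(x,y_j)\prod_{j>s}a(x,y_j),\\
  \psi(y)&=\prod_{j\leq s}f(y_j,y)\prod_{i\leq r}b(x_i,y)\prod_{i>r}a(x_i,y).
\end{align*}
Let $\phi_i$ denote $\phi(x_i)$ without its singular factor $f(x_i,x_i)$, and
define $\psi_j$ likewise.

\emph{The terms.} Fix $I,J$ of size $k$. We order the disjoint union of $I$
and~$J$ by putting $I$ first, and attach three numbers to each of its
elements~$e$:
\[
  (z_e,w_e,t_e)=(x_i,\om^2x_i,\om x_i)\quad\text{for } e=i\in I,\qquad
  (z_e,w_e,t_e)=(y_j,\om y_j,\om^2y_j)\quad\text{for } e=j\in J.
\]
By~\eqref{eq.schur}, the term $(I,J)$ divided by $Z_n$ is $(-1)^k$ times
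\begin{equation}\label{eq.term}
  3^{k(n-k)}\,W_{I,J}\,\frac{S_k(w)\,S_{n-k}(x_{\bar I},y_{\bar J})}{S_n(z)}.
\end{equation}
Since $\{z_e,w_e\}=\{\om t_e,\om^2t_e\}$, applying~\eqref{eq.recS} $2k$ times gives
\begin{equation}\label{eq.remove}
  S_{n-k}(x_{\bar I},y_{\bar J})=S_{n+k}(z,w)\prod_e\frac{t_e-z_e}{\Pi(t_e)}
  \prod_{e<e'}\frac{(t_e-z_{e'})(t_{e'}-z_e)}{Q(t_e,t_{e'})}.
\end{equation}
So Lemma~\ref{lem.pf} applies. Besides the Pfaffian, \eqref{eq.term} then
consists of factors that depend on one element $e$ and factors that depend on a
pair $e<e'$. The latter are listed here according to their origin:
\[
\renewcommand{\arraystretch}{2.2}
\begin{array}{c|ccc|c}
  (z_e,z_{e'}) & 3^{-k^2}W_{I,J} & \eqref{eq.remove} & \Delta(w^3)/\Delta(w)^2 & \text{product}\\ \hline
  (x,x') & \dfrac{(x'-x)^2}{Q(x,x')} & -\om^2 & \dfrac{\om^2Q(x,x')}{x'-x} & t_e-t_{e'}\\
  (y,y') & \dfrac{(y'-y)^2}{Q(y,y')} & -\om & \dfrac{\om\,Q(y,y')}{y'-y} & t_e-t_{e'}\\
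  (x,y) & \dfrac{-\om}{(x-\om y)^2} & -\om^2\,\dfrac{x-\om^2y}{x-y}
     & -\om^2\,\dfrac{(x-y)(x-\om y)}{x-\om^2y} & \dfrac1{t_{e'}-t_e}
\end{array}
\]
By Cauchy's determinant, the product over all pairs is
$(-1)^{\binom k2}\det\bigl(1/(\om^2y_j-\om x_i)\bigr)_{i\in I,j\in J}$. Moreover
\[
  (\om-1)x_i\phi_i\cdot(\om^2-1)y_j\psi_j=3x_iy_j\phi_i\psi_j
  =\Res_{x=x_i}\phi(x)\cdot\Res_{y=y_j}\psi(y).
\]
Hence the sum of~\eqref{eq.term} over all $I,J$ of size $k$ is the sum of the
residues of
\begin{equation}\label{eq.integrand}
  \frac{(-1)^{\binom k2}}{k!^2}\Pf\bigl(L(w_e,w_{e'})\bigr)
  \det\left(\frac1{\om^2\eta_j-\om\xi_i}\right)
  \prod_{i=1}^k\frac{3^n\phi(\xi_i)\,\psi(\eta_i)}{\Pi(\om\xi_i)\,\Pi(\om^2\eta_i)}
\end{equation}
at $\xi_i\in\{x_1,\dots,x_r\}$ and $\eta_i\in\{y_1,\dots,y_s\}$, where now
$w=(\om^2\xi_1,\dots,\om^2\xi_k,\om\eta_1,\dots,\om\eta_k)$. Repeated points
contribute nothing, because of the determinant.

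\emph{The limit.} Let all $x_i,y_j$ be close to~$1$. Apart from the poles of
$\phi$ and $\psi$, the only singularities of~\eqref{eq.integrand} near
$\xi_i=\eta_j=1$ are the simple poles of $L(\om^2\xi,\om\eta)$ at $\xi=\eta$. In
these entries we replace $S_{n+1}/S_n$ by
\[
  \frac{S_{n+1}(z,\om^2\xi,\om\eta)}{S_n(z)}-\prod_{i=1}^n(\xi-x_i)(\eta-y_i).
\]
This does not change the residues in question, and it removes the poles,
by~\eqref{eq.recS}. The sum of residues is now an integral over fixed small
circles around~$1$, and we may set all $x_i=y_j=1$.

We substitute $u=1-p(\xi)$ and $v=1-1/p(\eta)$, which are local coordinates
at~$1$. With $a=a(\xi)$ and $b=b(\eta)$, direct calculation gives
\begin{align*}
  p(\om^2\xi)&=1/u, & a(\om^2\xi)&=-\om ua, & \phi(\xi)&=a^nu^{-r}(1-u)^s,\\
  p(\om\eta)&=v, & a(\om\eta)&=-\om^2b, & \psi(\eta)&=b^nv^{-s}(1-v)^r,
\end{align*}
as well as
\[
  \om^2\eta-\om\xi=\kappa ab\,(1-u-v),\qquad
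  \Pi(\om\xi)\Pi(\om^2\eta)=(3ab)^{2n},\qquad
  d\xi\,d\eta=3a^2b^2\,du\,dv.
\]
By \eqref{eq.bridge} and~\eqref{eq.moebius},
\[
  L(w,w')=3^{n-1}\kappa\,\bigl(a(w)a(w')\bigr)^{n-1}K_0\bigl(p(w),p(w')\bigr),\qquad
  K_0(p,q)=\frac{(q-p)H(p,q)}{(1-p+pq)(1-q+pq)}.
\]
All powers of $3$, $\kappa$, $a$ and $b$ now cancel. What is left is the
integral~\eqref{eq.T}, except that the three kinds of entries of the Pfaffian
are
\[
  (uu')^{n-1}K_0(1/u,1/u')=-K_0(u,u'),\qquad
  \frac{(1-uv)\bigl(\hat H(u,v)-u^nv^n\bigr)}{(1-u-v)(u+v-uv)},\qquad K_0(v,v').
\]
By partial fractions, these differ from $-K(u,u')$, $M(u,v)$, $K(v,v')$ by power
series all of whose monomials contain some variable to a power at least~$n$. As
$r,s\leq n$, the differences do not contribute. This proves the first assertion.

Expanding the Pfaffian in~\eqref{eq.T} into monomials gives
$T_k=\sum_{|U|=2k}\Pf\mathbf A_U\Pf\mathbf C_U$. The last equality
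in~\eqref{eq.finite} is the standard expansion of the Pfaffian of a sum, in the
form $\bigl(\sum_U\Pf A_U\Pf B_U\bigr)^2=\det(\mathbf I-AB)$ for antisymmetric
$A,B$; see~\cite{Rains}.
\end{proof}

As an example take $n=5$, $r=2$, $s=3$. From Lemma~\ref{lem.H}(a) one finds
\[
  (M_{i,j})=\frac1{429}\begin{pmatrix}42&147&282\\147&544&1126\end{pmatrix},\quad
  (\gamma_{i,j})=\begin{pmatrix}0&3&-2\\0&-1&1\end{pmatrix},\quad
  K_{0,1}=\frac{42}{429},\quad K_{1,2}=\frac{161}{429}.
\]
This gives $T_1=459/429$, $T_2=44/429$ and $P_5(2,3)=14/429$. Indeed, the
matrices in question consist of two ASMs of orders $2$ and $3$ placed along the
antidiagonal, and $A_2A_3=14$.

\section{Proof of the Tracy--Widom Law}\label{sec.tw}

For $|u|<1$ let $R(u)=\sqrt{1-u+u^2}$, with $R(0)=1$; this function is analytic
and has no zeros. We parametrize the arc~\eqref{eq.arctic} by $0<\tau<1$:
\begin{equation}\label{eq.param}
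  \alpha=1-\frac{2-\tau}{2R(\tau)},\qquad
  \beta=1-\frac{1+\tau}{2R(\tau)},\qquad
  \sigma=\frac{3^{1/3}(1-\tau)^{2/3}}{2R(\tau)\,\tau^{1/3}}.
\end{equation}
Here $\alpha$ increases from $0$ to $\frac12$. Replacing $\tau$ by
$\bar\tau=1-\tau$ exchanges $\alpha$ and~$\beta$. Define
\[
  g(u)=\int_{1/2}^u\frac{dt}{1+R(t)},\qquad
  \Lambda(u)=g(u)-\alpha\log u+\beta\log(1-u).
\]
Near the interval $(0,1)$ we have $g(1-u)=-g(u)$. An antiderivative of
$1/(1+R)$ is the logarithm of $(1-t+R)(1+R)/(2-t+R)^3$. Evaluating it at $0$
and~$1$ shows that
\begin{equation}\label{eq.g0}
  e^{2g(0)}=\tfrac{16}{27}.
\end{equation}
We need three lemmas: one on the size of $H$, one on the contours, and one on
the entries of the Pfaffian.

\begin{lem}\label{lem.size}
On compact subsets of $\{|u|<1,\ |v|<1\}$, the functions
$H(u,v)\,e^{-ng(u)-ng(v)}$ and $\hat H(u,v)\,e^{-ng(u)-ng(v)}$ are bounded
uniformly in~$n$.
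\end{lem}
\begin{proof}
Up to a constant, $h_n(u)$ is the coefficient of $t^{n-1}$ in
$(1-t)^{-n}(1-ut)^{-n}$. Hence $h_n(e^{2\ii\theta})$ is a multiple of
$e^{\ii(n-1)\theta}C_{n-1}^{(n)}(\cos\theta)$, where $C_{n-1}^{(n)}$ is a
Gegenbauer polynomial, and all zeros of $h_n$ lie on the unit circle. So
$\varphi=h_n'/(nh_n)$ and $\varphi'$ are bounded on each disc $|u|\leq\rho<1$,
uniformly in~$n$. The hypergeometric equation
\[
  u(1-u)h_n''-2(n-1+u)h_n'+n(n-1)h_n=0
\]
then gives $u(1-u)\varphi^2-2\varphi+1=O(1/n)$ on this disc. With
$X=1-u(1-u)\varphi$, this says that
\[
  (\varphi-g')(X+R)=O(1/n),\qquad\text{and it implies}\qquad X^2=R^2+O(1/n).
\]
Since $X(0)=R(0)$ and $R$ has no zeros, continuity forces $X=R+O(1/n)$. Thus
$\varphi=g'+O(1/n)$, and integration yields $h_n(u)=O(e^{ng(u)-ng(0)})$. By
Stirling's formula and~\eqref{eq.g0},
\[
  \frac{A_{n-1}}{A_n}=\binom{2n-2}{n-1}\Big/\binom{3n-2}{n-1}=O(e^{2ng(0)}).
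\]
Now use Lemma~\ref{lem.H}(a). The factor $1-uv$ does not vanish, and the factor
$v-u$ is removed by the maximum principle in $v$ on a slightly larger disc.
\end{proof}

\begin{lem}\label{lem.steep}
We have $\Lambda'(\tau)=\Lambda''(\tau)=0$ and
$\Lambda'''(\tau)=-2\sigma^3/\bar\tau^3$. The function
$\Re\Lambda(\tau e^{\ii\theta})$ is strictly decreasing for
$0\leq\theta\leq\pi$.
\end{lem}
\begin{proof}
Put $m=1-\beta\in(\frac12,1)$. Since $u(1-u)=1-R^2$, we get
\[
  u\Lambda'(u)=Y(u)+\beta-\alpha,\qquad Y(u)=\frac{m-R(u)}{1-u},\qquad
  Y'(u)=\frac1{(1-u)^2}\left(m-\frac{1+u}{2R(u)}\right).
\]
The derivative of $(1+u)/(2R)$ is $3(1-u)/(4R^3)$. It follows that
$Y(\tau)=\alpha-\beta$, $Y'(\tau)=0$ and $Y''(\tau)=-3/(4\bar\tau R(\tau)^3)$,
which is the first assertion. It also follows that $Y'(-\tau)>0$.

The derivative of $\Re\Lambda(\tau e^{\ii\theta})$ is $-\Im Y(\tau e^{\ii\theta})$,
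and this is negative for $\theta$ slightly less than~$\pi$. So it suffices to
show that $Y(u)$ is not real when $u$ is non-real and $|u|=\tau$. Suppose that
$Y(u)=y$ is real. Then $u$ and its conjugate are the roots of the nonzero real
polynomial
\[
  q_y(t)=1-t+t^2-(m-y+yt)^2.
\]
This polynomial takes a positive value on the real line and has no real root, so
$|y|<1$. The product of its roots is
\[
  \chi(y)=\frac{1-(m-y)^2}{1-y^2},\qquad\text{and}\qquad
  \chi'(y)=\frac{2m(1-my+y^2)}{(1-y^2)^2}>0.
\]
For $y_0=Y(\tau)\in(-\frac12,\frac12)$, the polynomial $q_{y_0}$ has the double
root~$\tau$. Hence $\chi(y_0)=\tau^2=\chi(y)$ and $y=y_0$. But $q_{y_0}$ has no
non-real roots, a contradiction.
\end{proof}

From now on $\tau$ is determined by $\alpha=r/n$. We assume that it stays in a
compact subset of $(0,1)$ and that $s=\beta n+O(n^{1/3})$. Constants may depend
on these bounds but not on~$n$, and $n$ is large. Put
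$\eps=\bar\tau/(\sigma n^{1/3})$, and let $\mathcal C_1$ and $\mathcal C_2$ be the
circles of radii $\tau-\eps$ and $\bar\tau-\eps$ around~$0$. We split the weight
in~\eqref{eq.T} as
\[
  \frac{(1-u)^s}{u^r}\,\frac{(1-v)^r}{v^s}=\Omega_1(u)\,\Omega_2(v),\qquad
  \Omega_1(u)=e^{-ng(\tau)}\Bigl(\frac\tau u\Bigr)^r\Bigl(\frac{1-u}{\bar\tau}\Bigr)^s,\qquad
  \Omega_2(v)=\frac1{\Omega_1(1-v)}.
\]
Thus $\Omega_2$ arises from $\Omega_1$ by exchanging $(\tau,r)$ and
$(\bar\tau,s)$.

\begin{lem}\label{lem.bounds}
There are $c,C>0$ such that, with $\mu(u)=\exp\bigl(-cn^{2/3}(\arg u)^2\bigr)$
and $|\arg u|\leq\pi$,
\begin{align}
  \bigl|\Omega_1(u)\Omega_2(v)\hat H(u,v)\bigr|&\leq C\mu(u)\mu(v)
     &&(u\in\mathcal C_1,\ v\in\mathcal C_2),\label{eq.b1}\\
  \Bigl|\Omega_1(u)\Omega_2(v)\Bigl(M(u,v)-\frac{\hat H(u,v)}{1-u-v}\Bigr)\Bigr|&\leq C\mu(u)\mu(v)
     &&(u\in\mathcal C_1,\ v\in\mathcal C_2),\label{eq.b2}\\
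  \bigl|\Omega_e(u)\Omega_e(v)K(u,v)\bigr|&\leq C\mu(u)\mu(v)
     &&(u,v\in\mathcal C_e,\ e=1,2).\label{eq.b3}
\end{align}
\end{lem}
\begin{proof}
We first claim that
\begin{equation}\label{eq.decay}
  \bigl|e^{ng(u)}\Omega_e(u)\bigr|\leq C\mu(u)\qquad(u\in\mathcal C_e).
\end{equation}
Let $e=1$ and $\theta=\arg u$. By Lemma~\ref{lem.steep} we have
$u\Lambda'(u)=-c_0\ell^2+O(|\ell|^3)$, where $\ell=\log(u/\tau)$ and $c_0>0$. So
for $|\theta|\leq\delta$, with a small fixed $\delta$, and
$\tau-\eps\leq|u|\leq\tau$, the derivative of $\Re\Lambda$ with respect to
$\log|u|$ is at least $c_0\theta^2/2-O(\eps^2)$. Integrating inwards from the
circle $|u|=\tau$, on which $\Re\Lambda\leq\Lambda(\tau)$, we get
\[
  n\Re\bigl(\Lambda(u)-\Lambda(\tau)\bigr)\leq O(1)-c_1n^{2/3}\theta^2
  \qquad(u\in\mathcal C_1)
\]
with $c_1>0$. For $|\theta|\geq\delta$ the left side is at most $-c_2n$ with
$c_2>0$, again by Lemma~\ref{lem.steep}. The remaining factor
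$|(1-u)/\bar\tau|^{s-\beta n}$ is $\exp O(1+n^{1/3}|\theta|)$. This
proves~\eqref{eq.decay} for $e=1$. The case $e=2$ is the same, with $\bar\tau$ in
place of~$\tau$. Together with Lemma~\ref{lem.size} we obtain~\eqref{eq.b1}, and
the same bound for $\Omega_e(u)\Omega_e(v)H(u,v)$ on $\mathcal C_e\times\mathcal C_e$.

Next we show that the monomials in \eqref{eq.M} and~\eqref{eq.K} are
exponentially small after weighting. Put
$E(\tau)=\beta\log\frac{1+\tau}{1-\tau}$. On $\mathcal C_1$ we have
$|\Omega_1|\leq\exp n\bigl(E(\tau)-g(\tau)+o(1)\bigr)$, and on $\mathcal C_2$ the
same holds for $\Omega_2$ with~$\bar\tau$. So we need, for all $0<\tau<1$,
\begin{equation}\label{eq.small}
  \log(\tau\bar\tau)+E(\tau)+E(\bar\tau)<0,\qquad \log\tau+2E(\tau)<2g(\tau).
\end{equation}
With $R=R(\tau)\geq\sqrt3/2$ we have
\[
  \beta=\frac{3\bar\tau^2}{2R\,(2R+1+\tau)}\leq\frac{2\bar\tau^2}3,
  \qquad\text{hence}\qquad
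  E(\tau)\leq\frac{2\bar\tau^2}3\cdot\frac{2\tau}{1-\tau^2}
  =\frac{4\tau\bar\tau}{3(1+\tau)}\leq\frac{2\bar\tau}3.
\]
The first inequality in~\eqref{eq.small} follows from $\frac23<\log4$. For the
second we use $\log\tau\leq-2\bar\tau/(1+\tau)$ and get
\[
  \log\tau+2E(\tau)\leq\frac{2(1-\tau)(4\tau-3)}{3(1+\tau)}<\tau-\frac35
  <\tau-\log\frac{27}{16}\leq2g(\tau).
\]
Here the first strict inequality amounts to $55\tau^2-64\tau+21>0$, and the last
step uses~\eqref{eq.g0} and $g'\geq\frac12$.

Thus the weighted numerators of the three polynomial fractions in \eqref{eq.M}
and~\eqref{eq.K} are $O(\mu(u)\mu(v))$. This stays true if $v$ is moved by at
most $2/n$. Each denominator is linear in $v$, with leading coefficient bounded
away from zero. If $\arg u$ and $\arg v$ are both small, the denominator is close
to $1-\tau\bar\tau\geq\frac34$, and we are done. Otherwise we lose at most a
factor $O(n)$ in the division. This is clear if $v$ has distance at least $1/n$
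from the zero of the denominator. If not, it follows from the maximum principle
on the disc of radius $2/n$ around~$v$, since the quotient is a polynomial. As
one of the two arguments is bounded away from zero, halving $c$ absorbs the
factor~$n$.
\end{proof}

Recall that the GUE Tracy--Widom distribution~\cite{TW} is
\begin{equation}\label{eq.F2}
  F_2(\xi)=\sum_{k\geq0}\frac{(-1)^k}{k!}\int_{(\xi,\infty)^k}
  \det\bigl(K_{\mathrm{Ai}}(t_i,t_j)\bigr)\,dt_1\cdots dt_k,
\end{equation}
where the Airy kernel is the following integral over the upward lines
$\Re\zeta=-1$ and $\Re\eta=1$:
\[
  K_{\mathrm{Ai}}(t,t')=\iint\frac{e^{\eta^3/3-t\eta-\zeta^3/3+t'\zeta}}{\eta-\zeta}\,
  \frac{d\zeta\,d\eta}{(2\pi\ii)^2}.
\]

\begin{thm}\label{thm.tw}
Let $r=r(n)$ be integers such that $r/n$ converges to a number in
$(0,\frac12)$. Define $\beta$ and $\sigma$ by~\eqref{eq.param} with $\alpha=r/n$.
If the integers $s=s(n)$ satisfy $(\beta n-s)/(\sigma n^{1/3})\to\xi\in\mathbb R$,
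then $P_n(r,s)\to F_2(\xi)$. In particular, for all real $\xi$,
\[
  \lim_{n\to\infty}\operatorname{Prob}\left(\frac{\beta n-X_r}{\sigma n^{1/3}}\leq\xi\right)=F_2(\xi).
\]
\end{thm}
\begin{proof}
In~\eqref{eq.T} we integrate over $\mathcal C_1$ and $\mathcal C_2$, where
$|1-u-v|\geq2\eps$. We multiply the row and column of $u_i$ in the Pfaffian by
$\eps^{1/2}\Omega_1(u_i)$, those of $v_i$ by $\eps^{1/2}\Omega_2(v_i)$, and all
entries of the determinant by~$\eps$. This absorbs the weights and leaves the
measure $\prod_i\eps^{-2}du_i\,dv_i/(2\pi\ii)^2$.

By Lemma~\ref{lem.bounds}, each entry of the new Pfaffian is bounded by $C$ times
the values of $\mu$ at its two variables. The entries of the new determinant are
bounded by $\frac12$. Apply Hadamard's inequality to the determinant and to the
square of the Pfaffian. Since $\eps^{-1}\int\mu(u)\,|du|$ is bounded on both
circles, we obtain
\begin{equation}\label{eq.dom}
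  |T_k|\leq\frac{C_1^k\,k^k}{k!^2}
\end{equation}
with $C_1$ independent of $k$ and~$n$.

Now fix $k$ and write $u=(\tau-\eps)e^{\ii\eps t/\tau}$ and
$v=(\bar\tau-\eps)e^{-\ii\eps t'/\bar\tau}$. For fixed real $t,t'$ this means
\[
  u=\tau+\eps\bigl(\zeta+o(1)\bigr),\qquad 1-v=\tau+\eps\bigl(\eta+o(1)\bigr),
  \qquad \zeta=-1+\ii t,\quad\eta=1+\ii t'.
\]
With the orientations taken into account, $\eps^{-2}du\,dv$ tends to
$d\zeta\,d\eta$ on the upward lines, and $\eps/(1-u-v)$ tends to
$1/(\eta-\zeta)$. By Lemma~\ref{lem.steep} we have
$n\eps^3\Lambda'''(\tau)=-2$, and $(\beta n-s)\eps/\bar\tau\to\xi$. Therefore
\[
  e^{ng(u)}\Omega_1(u)\to e^{-\zeta^3/3+\xi\zeta},\qquad
  e^{ng(v)}\Omega_2(v)=\frac1{e^{ng(1-v)}\Omega_1(1-v)}\to e^{\eta^3/3-\xi\eta}.
\]
The analytic function $\hat H(u,v)e^{-ng(u)-ng(v)}$ is uniformly bounded near
$(\tau,\bar\tau)$, by Lemma~\ref{lem.size}. It equals~$1$ on the line $u+v=1$, by
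Lemma~\ref{lem.H}(b). So by Cauchy's estimates it is $1+O(\eps)$ at our points.
Together with~\eqref{eq.b2} this gives
\[
  \eps\,\Omega_1(u)\Omega_2(v)M(u,v)\to
  \frac{e^{\eta^3/3-\xi\eta-\zeta^3/3+\xi\zeta}}{\eta-\zeta}.
\]
The two diagonal blocks of the Pfaffian tend to zero, by~\eqref{eq.b3}. In the
limit, the Pfaffian is thus $(-1)^{\binom k2}$ times the determinant of its
off-diagonal block. The functions $\mu$ provide a Gaussian majorant, and
dominated convergence shows that
\[
  T_k\to\frac1{k!^2}\int\det\left(\frac1{\eta_j-\zeta_i}\right)^{\!2}
  \prod_{i=1}^ke^{\eta_i^3/3-\xi\eta_i-\zeta_i^3/3+\xi\zeta_i}\,
  \frac{d\zeta_i\,d\eta_i}{(2\pi\ii)^2}.
\]
By antisymmetry, one of the two determinants may be replaced by
$k!\prod_i(\eta_i-\zeta_i)^{-1}$. Writing
$e^{-\xi(\eta-\zeta)}/(\eta-\zeta)=\int_\xi^\infty e^{-t(\eta-\zeta)}dt$, we see
that the limit of $(-1)^kT_k$ is the $k$-th term of~\eqref{eq.F2}. The
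bound~\eqref{eq.dom} allows us to sum over~$k$, and Theorem~\ref{thm.pf} gives
$P_n(r,s)\to F_2(\xi)$. For the last assertion take
$s=\lceil\beta n-\xi\sigma n^{1/3}\rceil$.
\end{proof}

On the diagonal we have $\tau=\frac12$, $\alpha=\beta=1-\sqrt3/2$ and
$\sigma=2^{-1/3}3^{-1/6}$, and the curve has slope $-1$. Hence the side of the
largest zero square fluctuates on the scale $2^{-4/3}3^{-1/6}n^{1/3}$. This
special case is the result of \cite{CP25,Li}.

\section{The General Frozen Shape}\label{sec.gen}

Theorem~\ref{thm.tw} concerns one point of the boundary at a time. The whole
boundary is expected to converge locally to the Airy$_2$ process (see~\cite{ACJ}),
and we have not proved this. A direct approach would need the probability that
an ASM vanishes on a Young diagram with several corners. We do not know a
Pfaffian for it.

It would also be interesting to attach a weight to each entry $-1$. The proof of
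Proposition~\ref{prop.ie} uses only the symmetries and recursions of the
six-vertex model, so it should carry over. Lemma~\ref{lem.pf}, on the other hand,
depends on the cube root of unity, and a substitute for the
bound~\eqref{eq.dom} would have to be found.

Finally, the polynomial $H$ is, up to normalization, also a doubly refined
enumeration of descending plane partitions~\cite{BDZ}. So~\eqref{eq.finite}
expresses the frozen corner of an ASM through boundary statistics of the tilings
counted by Andrews's determinant. We would like to know whether the whole
Pfaffian counts rhombus tilings of some region, possibly with signs, as the
shifted determinants of~\cite{KT} do.

\begin{thebibliography}{99}
\small

\bibitem{Aggarwal} A.~Aggarwal. Arctic boundaries of the ice model on three-bundle domains. \emph{Invent. Math.} 220:611--671, 2020.

\bibitem{Andrews} G.~E. Andrews. Plane partitions (III): The weak Macdonald conjecture. \emph{Invent. Math.} 53:193--225, 1979.

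\bibitem{ACJ} A.~Ayyer, S.~Chhita, and K.~Johansson. GOE fluctuations for the maximum of the top path in alternating sign matrices. \emph{Duke Math. J.} 172, 2023.

\bibitem{BKMM} J.~Baik, T.~Kriecherbauer, K.~T.-R. McLaughlin, and P.~D. Miller. \emph{Discrete Orthogonal Polynomials: Asymptotics and Applications}. Princeton University Press, 2007.

\bibitem{BDZ} R.~E. Behrend, P.~Di Francesco, and P.~Zinn-Justin. A doubly-refined enumeration of alternating sign matrices and descending plane partitions. \emph{J. Combin. Theory Ser. A} 120:409--432, 2013.

\bibitem{CP08} F.~Colomo and A.~G. Pronko. Emptiness formation probability in the domain-wall six-vertex model. \emph{Nuclear Phys. B} 798:340--362, 2008.

\bibitem{CP10} F.~Colomo and A.~G. Pronko. The limit shape of large alternating sign matrices. \emph{SIAM J. Discrete Math.} 24:1558--1571, 2010.

\bibitem{CP24} F.~Colomo and A.~G. Pronko. Evaluation of integrals for the emptiness formation probability in the square-ice model. \emph{Nuclear Phys. B} 1004, 2024.

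\bibitem{CP25} F.~Colomo and A.~G. Pronko. Frozen-corner enumeration of alternating sign matrices. Preprint, 2025.

\bibitem{DKTW} H.~Du, C.~Koutschan, T.~Thanatipanonda, and E.~Wong. Binomial determinants for tiling problems yield to the holonomic ansatz. \emph{European J. Combin.} 99:103437, 2022.

\bibitem{FR} I.~Fischer and M.~Reibnegger. A new antisymmetrizer-to-determinant formula and a conjecture of Colomo and Pronko. arXiv:2608.24548, 2026.

\bibitem{IOTZ} M.~Ishikawa, S.~Okada, H.~Tagawa, and J.~Zeng. Generalizations of Cauchy's determinant and Schur's Pfaffian. \emph{Adv. in Appl. Math.} 36:251--287, 2006.

\bibitem{Korepin} V.~E. Korepin. Calculation of norms of Bethe wave functions. \emph{Comm. Math. Phys.} 86:391--418, 1982.

\bibitem{KT} C.~Koutschan and T.~Thanatipanonda. A curious family of binomial determinants that count rhombus tilings of a holey hexagon. \emph{J. Combin. Theory Ser. A} 166:352--381, 2019. arXiv:1709.02616.

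\bibitem{Kratt} C.~Krattenthaler. Descending plane partitions and rhombus tilings of a hexagon with a triangular hole. \emph{European J. Combin.} 27:1138--1146, 2006.

\bibitem{Kuperberg} G.~Kuperberg. Another proof of the alternating-sign matrix conjecture. \emph{Int. Math. Res. Not.} 1996(3):139--150.

\bibitem{Li} Y.~Li. The Colomo--Pronko conjecture for frozen-corner alternating sign matrices. arXiv:2609.14351, 2026.

\bibitem{MRR} W.~H. Mills, D.~P. Robbins, and H.~Rumsey. Alternating sign matrices and descending plane partitions. \emph{J. Combin. Theory Ser. A} 34:340--359, 1983.

\bibitem{Okada98} S.~Okada. Applications of minor summation formulas to rectangular-shaped representations of classical groups. \emph{J. Algebra} 205:337--367, 1998.

\bibitem{Okada06} S.~Okada. Enumeration of symmetry classes of alternating sign matrices and characters of classical groups. \emph{J. Algebraic Combin.} 23:43--69, 2006.

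\bibitem{Rains} E.~M. Rains. Correlation functions for symmetrized increasing subsequences. arXiv:math/0006097, 2000.

\bibitem{Stroganov} Yu.~G. Stroganov. Izergin--Korepin determinant at a third root of unity. \emph{Theoret. and Math. Phys.} 146:53--62, 2006.

\bibitem{TW} C.~A. Tracy and H.~Widom. Level-spacing distributions and the Airy kernel. \emph{Comm. Math. Phys.} 159:151--174, 1994.

\bibitem{Z1} D.~Zeilberger. Proof of the alternating sign matrix conjecture. \emph{Electron. J. Combin.} 3(2):R13, 1996.

\bibitem{Z2} D.~Zeilberger. Proof of the refined alternating sign matrix conjecture. \emph{New York J. Math.} 2:59--68, 1996.

\end{thebibliography}

\end{document}
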